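\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\ep}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\qed}{\hfill$\Box$\medskip}

\title{The Square Root Threshold for Saturation of Normed Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $V$ be a $k$-dimensional normed space. We show that if
$k\le cm/\sqrt n$, or if $k\le n/(2(n-m))$, then some $n$-dimensional
space contains a $1$-complemented isometric copy of $V$ in each of its
$m$-dimensional subspaces. This improves the saturation theorem of Szarek
and Tomczak-Jaegermann, by a logarithm for small $m$ and by a power of $n$
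for small codimension. We also show that the threshold $m\approx\sqrt n$
is optimal up to logarithms. The reason is that every $n$-dimensional
normed space has a subspace of dimension $\lfloor\sqrt n\rfloor$ with
unconditional basis constant $O(\log^4n)$.
\end{abstract}

\section{Introduction}

A recurring theme in the local theory of Banach spaces is that a space
becomes simpler when one passes to a well chosen subspace or quotient.
Dvoretzky's theorem and Milman's quotient of subspace theorem are the
classical instances. Szarek and Tomczak-Jaegermann \cite{ST1}, answering
questions from \cite{M}, found a limit to this principle. They proved that
if $V$ is any normed space whose dimension $k$ satisfies
\begin{equation}\label{old}
k\le c\min\{m/\sqrt n,\ m^2/(n\log n)\},
\end{equation}
then there is an $n$-dimensional space all of whose quotients of dimension
at least $m$ contain a $1$-complemented isometric copy of $V$. By duality
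the same holds for subspaces. The sequel \cite{ST2} controls the cotype of
the ambient space but does not enlarge the range (\ref{old}), and we know
of no later improvement.

Two questions arise. Can (\ref{old}) be relaxed? And is the barrier at
$m\approx\sqrt n$ a defect of the random construction, or do all normed
spaces have well behaved subspaces of that dimension? The second question
is tied to the old problem of finding large subspaces with a good
unconditional basis. Spaces whose large subspaces are all badly
conditional go back to \cite{FKP} and \cite{FJ}. In the positive
direction, Amir and Milman \cite{AmM} and Gowers \cite{Go} obtained
subspaces whose dimension is a power of $n$, under a growth hypothesis on
Rademacher averages. For arbitrary spaces, the best result known to us is
that of Alon and Milman \cite{AlM}, which gives a copy of $\ell_2^r$ or
$\ell_\infty^r$ with $r=\exp(c\sqrt{\log n})$.

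In this paper we remove the second term of (\ref{old}) and go well beyond
the first one when $n-m\ll\sqrt n$. We then show that the barrier at
$\sqrt n$ is real, by finding almost unconditional subspaces of that
dimension in every space. For spaces $V$ within a polylogarithmic distance
of a Euclidean space, this determines the admissible dimension up to
logarithms for all $m\le n/2$. For general $V$ a gap remains, which is
described at the end of Section \ref{results}.

Our random space is the one from \cite{ST1}, and we keep the three step
scheme of Gluskin \cite{G1} used there. What changes is the choice of the
copy of $V$. We obtain it by projecting a Gaussian matrix onto a convex
set of large measure, a device borrowed from discrepancy theory
\cite{G2,R}. The unconditional subspaces are spanned by random subsets of
a Dvoretzky--Rogers basis. Talagrand \cite{T} used random selection in a
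related problem, and our counting argument is in the spirit of sample
compression \cite{LW}.

Section \ref{results} states the results. Section \ref{main} contains the
random construction, and Section \ref{codim} treats small codimension.
Unconditional subspaces are found in Section \ref{unc} and used in Section
\ref{limits} to bound saturation from above. One auxiliary lemma is proved
in the Appendix.

All spaces are real. The Euclidean norm, as well as the cardinality of a
set, is denoted by $|\cdot|$. We write $\|\cdot\|_\op$ and $\|\cdot\|_\HS$
for the operator and Hilbert--Schmidt norms of a matrix, and $x1_B$ for
the vector which equals $x$ on $B$ and $0$ elsewhere. The letters $c,C$
denote positive universal constants that may change from line to line.

\section{Description of results}\label{results}

Call $X$ {\em $(V,m)$-saturated} if every subspace of $X$ of dimension at
least $m$ contains an isometric copy of $V$ that is $1$-complemented in
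$X$. Every quotient of $X^*$ of dimension at least $m$ then contains a
$1$-complemented isometric copy of $V^*$. The hypotheses below are the
same for $V$ and $V^*$, so our first theorem holds for quotients as well.

\begin{thm}\label{sat}
Let $1\le m<n$. Let $V$ be a $k$-dimensional normed space and let
$D=d(V,\ell_2^k)$ be its Banach--Mazur distance to the Euclidean space.
Assume that
$$
{\rm(i)}\quad D\sqrt k\le c\,\frac m{\sqrt n}\qquad\mbox{or}\qquad
{\rm(ii)}\quad k\le\frac n{2(n-m)}.
$$
Then there exists an $n$-dimensional $(V,m)$-saturated space. In case
{\rm(i)} it can be taken to be a subspace of $\ell_\infty^N(V)$ with
$N=n^3$.
\end{thm}

Since $D\le\sqrt k$, condition (i) holds for every $V$ with
$k\le cm/\sqrt n$. Thus a fixed space $V$ saturates as soon as
$m\ge C(V)\sqrt n$, whereas (\ref{old}) requires $m$ of order at least
$\sqrt{n\log n}$. (That a small value of $D$ can be exploited was pointed
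out in \cite{ST1}.) Condition (\ref{old}) never allows $k$ to exceed
$c\sqrt n$. By contrast, (ii) allows $k=\lfloor n^{1-\gamma}/2\rfloor$ in
codimension $n^\gamma$, and $k$ proportional to $n$ in bounded
codimension.

The converse results rest on the following statement about arbitrary
spaces.

\begin{thm}\label{uncond}
Let $1\le m\le n/2$. Every $n$-dimensional normed space contains vectors
$x_1,\dots,x_m$ such that, for all scalars $a_i$ and all signs $\ep_i$, we
have $\max|a_i|\le\|\sum a_ix_i\|$ and
\begin{equation}\label{uncineq}
\Bigl\|\sum\ep_ia_ix_i\Bigr\|\le C\log^2n\,\Bigl\|\sum a_ix_i\Bigr\|
+C\,\frac m{\sqrt n}\,\log^4n\ \max|a_i| .
\end{equation}
In particular, there is a subspace of dimension $\lfloor\sqrt n\rfloor$
with unconditional basis constant at most $C\log^4n$.
\end{thm}

The exponent $1/2$ cannot be raised. This follows, for example, from
Theorem \ref{sat} applied to the spaces of \cite{FKP}, whose local
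unconditional constant is of order $\sqrt k$.

Say that $V$ {\em $2$-embeds} in $E$ if there is a linear map $J:V\to E$
with $\|v\|\le\|Jv\|\le2\|v\|$ for all $v$. Our obstructions exclude even
such copies, whether or not they are complemented.

\begin{thm}\label{conv}
\begin{enumerate}
\item[\rm(a)] Let $m\le n/2$. There is a space $V$ with
$$
\dim V\le C\log^6n+C\,\frac{m^2}n\log^{11}n,\qquad
d(V,\ell_2^{\dim V})\le C\log^3n,
$$
such that every $n$-dimensional space has an $m$-dimensional subspace in
which $V$ does not $2$-embed.
\item[\rm(b)] Let $\theta<1$, $m\le\theta n$ and $k\ge C_\theta\sqrt m$.
Then every $n$-dimensional space has an $m$-dimensional subspace in which
$\ell_\infty^k$ does not $2$-embed.
\item[\rm(c)] Let $m\le n/4$ and $a\ge1$. There is a space $V$ with
$$
\dim V\le C_a\Bigl(\log^2n+\frac m{\sqrt n}\log^{3/2}n\Bigr)
$$
such that, for $N\le n^a$, every $n$-dimensional subspace of
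$\ell_\infty^N(V)$ has an $m$-dimensional subspace in which $V$ does not
$2$-embed.
\end{enumerate}
\end{thm}

Part (b) is an argument of the kind used in \cite{FJ} for subspaces of
$\ell_\infty^n$. We include it for completeness and claim no novelty for
it.

Let $k(n,m)$ be the largest $k$ such that, for every $V$ with
$\dim V\le k$, an $n$-dimensional $(V,m)$-saturated space exists. For
$m\le n/2$ the theorems give
\begin{equation}\label{summary}
\Bigl\lfloor c\,\frac m{\sqrt n}\Bigr\rfloor\le k(n,m)\le
C\min\Bigl\{\sqrt m,\ \Bigl(1+\frac{m^2}n\Bigr)\log^{11}n\Bigr\}.
\end{equation}
So $k(n,\lfloor n^\alpha\rfloor)$ grows like a power of $n$ if
$\alpha>1/2$, and is at most polylogarithmic if $\alpha\le1/2$. Also,
$k(n,m)$ is of exact order $\sqrt n$ when $m/n$ stays away from $0$ and
$1$. In two further settings the answer is determined, up to logarithms,
across the range of $m$.
\begin{itemize}
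\item For spaces $V$ at distance at most $C\log^3n$ from a Euclidean
space, the critical dimension is $1+m^2/n$, by Theorems \ref{sat}(i) and
\ref{conv}(a).
\item For general $V$, and ambient spaces contained in $\ell_\infty^N(V)$
with $N$ a fixed power $n^a$, $a\ge3$, the critical dimension is
$1+m/\sqrt n$, by Theorems \ref{sat}(i) and \ref{conv}(c). Up to duality,
this class contains the spaces built for the main theorem of \cite{ST1}.
\end{itemize}

We expect that the lower bound in (\ref{summary}) gives the right power of
$n$ with no restriction on the ambient space. We have not proved this for
$m=n^\alpha$, $1/2<\alpha<1$. Nor do we know the order of $k(n,m)$ when
$1\ll n-m\ll n$.

\section{The main construction}\label{main}

Case (i) of Theorem \ref{sat} follows from a statement about matrices.

\begin{prop}\label{tech}
Let $m\le n$, $1\le D\le\sqrt k$ and $D\sqrt k\le cm/\sqrt n$, and put
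$N=n^3$. There are $k\times n$ matrices $G_1,\dots,G_N$, with trivial
common kernel, such that for every $m$-dimensional $E\subset\R^n$ one can
find an index $j$ and a linear map $J:\R^k\to E$ with
$$
G_jJ=I\qquad\mbox{and}\qquad\|G_iJ\|_\op\le1/D\quad(i\ne j).
$$
\end{prop}

To deduce the theorem, identify $V$ with $\R^k$ so that
$|v|/D\le\|v\|_V\le|v|$, and let $X$ be $\R^n$ with the norm
$\max_i\|G_ix\|_V$. For $i\ne j$ we have
$\|G_iJv\|_V\le|v|/D\le\|v\|_V$. Hence $J:V\to X$ is an isometry, and
$JG_j$ is a norm one projection onto its range.

We use three standard facts about Gaussian measure. First, the singular
values of a $p\times q$ standard Gaussian matrix, $p\le q$, lie within
$\sqrt p+t$ of $\sqrt q$ with probability at least $1-2e^{-t^2/2}$
\cite{DS}. Second, a $1$-Lipschitz function of a standard Gaussian vector
exceeds its mean by $t$ with probability at most $e^{-t^2/2}$ \cite{DS}.
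Third, the Gaussian measure of an intersection of symmetric slabs is at
least the product of their measures (\v Sid\'ak \cite{Si}).

\medskip\noindent{\em Proof of Proposition \ref{tech}.}
The hypothesis implies $k\le c^2m$, $m\ge\sqrt n/c$ and $n\ge m\ge c^{-2}$,
so all of $n$, $m$ and $m/k$ are large when $c$ is small. Put
$$
k'=k+\log n,\qquad\beta^2=90\min\{n,mk'\},\qquad\sigma=\frac m{8D}.
$$
Let $\Lambda$ be a large universal constant. If $c$ is small enough in
terms of $\Lambda$, then
\begin{equation}\label{param}
\sigma^2\ge360\Lambda nk\qquad\mbox{and}\qquad\sigma^2\ge2\Lambda\beta^2k'.
\end{equation}
The first inequality is the hypothesis, and it implies the second when
$k\ge\log n$. When $k<\log n$, the second holds because
$\sigma^2/(\beta^2k')\ge m/(Ckk'^2)\ge\sqrt n/(Cc\log^3n)$.

Let the $G_i$ be independent standard Gaussian matrices. Their common
kernel is almost surely trivial. For $S\subset\{1,\dots,N\}$, let $G_S$ be
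the matrix obtained by stacking the $G_i$, $i\in S$. Let $\Omega_0$ be the
event that
\begin{equation}\label{omega}
\|G_S\|_\op^2\le30(n+|S|k')\quad\mbox{for all nonempty }S.
\end{equation}
Taking $t^2=10|S|\log n$ in the singular value estimate, we get
$\pp(\Omega_0^c)\le2\sum_{s\ge1}n^{3s}n^{-5s}<1/2$. On $\Omega_0$ we have
$\|G_i\|_\op^2\le90n$ for all $i$.

Fix a $1/4$-net $\Sigma$ of the unit sphere of $\R^k$ with
$|\Sigma|\le9^k$. Every $k\times k$ matrix $M$ satisfies
$\|M\|_\op\le2\max_{u,v\in\Sigma}|\langle Mu,v\rangle|$.

\medskip\noindent{\em Step I. One subspace.}
Fix an isometry $U:\R^m\to\R^n$ and put $A_i=G_iU$. These are independent
$k\times m$ standard Gaussian matrices. We claim that on $\Omega_0$,
outside an event of probability at most $e^{-3N}$, there are an index $j$
and an $m\times k$ matrix $K$ with
\begin{equation}\label{goal}
\|K\|_\op\le2\sqrt m,\quad\|A_jK-mI\|_\op\le\frac m4,\quad
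\|A_iK\|_\op\le\frac m{4D}\ \ (i\ne j).
\end{equation}

For a set $S$ of $n$ indices, consider the symmetric convex set
$$
\mathcal C_S=\{K\in\R^{m\times k}:\ |\langle A_iKu,v\rangle|\le\sigma
\mbox{ for all }i\in S,\ u,v\in\Sigma\}.
$$
Call $S$ {\em admissible} if $\mathcal C_S$ has standard Gaussian measure
at least $e^{-\ep m}$, where $\ep=2^{-11}$. This property depends only on
$(A_i)_{i\in S}$.

We first check that on $\Omega_0$ the set $S_0$ of indices of the $n$
largest norms $\|A_i\|_\op$ is admissible. Let $a_1\ge a_2\ge\cdots$ be
the decreasing rearrangement of these norms. Since
$\sum_{i\in S}\|A_i\|_\op^2\le\|G_SU\|_\HS^2\le m\|G_S\|_\op^2$,
(\ref{omega}) gives $a_s^2\le30m(n/s+k')$. Together with $a_s^2\le90n$,
this yields
\begin{equation}\label{as}
a_s^2\le\max\bigl\{90n\min(1,m/s),\ \beta^2\bigr\}.
\end{equation}
In particular, $\|A_i\|_\op\le\beta$ for $i\notin S_0$. By (\ref{param})
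and (\ref{as}),
$$
\sum_{s\le n}e^{-\sigma^2/2a_s^2}\le
\sum_{s\ge1}e^{-\Lambda k\max(1,s/m)}+ne^{-\Lambda k'}
\le3m\,e^{-\Lambda k}.
$$
The block of norm $a_s$ contributes at most $81^k$ slabs, each of measure
at least $1-2e^{-\sigma^2/2a_s^2}$. By \v Sid\'ak's inequality,
$\mathcal C_{S_0}$ has measure at least
$\exp(-12m\,81^ke^{-\Lambda k})\ge e^{-\ep m}$, as required.

Now fix any $S$ with $|S|=n$, condition on $(A_i)_{i\in S}$, and suppose
that $S$ is admissible. Let $\pi$ be the nearest point map onto
$\mathcal C_S$ in the Hilbert--Schmidt norm. It is odd and $1$-Lipschitz.
For $j\notin S$ put $K_j=\pi(A_j^T)$.

Call $j$ {\em defective} if
$$
\|A_jA_j^T-mI\|_\op>m/8\quad\mbox{or}\quad
\|K_j-A_j^T\|_\HS>\sqrt m/16.
$$
The first event has probability at most $2e^{-m/3200}$. For the second,
note that the distance from $A_j^T$ to $\mathcal C_S$ is a $1$-Lipschitz
function of $A_j$ which vanishes with probability at least $e^{-\ep m}$.
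Its mean is therefore at most $\sqrt{2\ep m}$, and it exceeds
$2\sqrt{2\ep m}=\sqrt m/16$ with probability at most $e^{-\ep m}$. Thus
$j$ is defective with probability at most $e^{-20}$.

Say that $j$ {\em collides} with $i\notin S\cup\{j\}$ if
$\|A_i\|_\op\le\beta$ and $\|A_iK_j\|_\op>2\sigma$. For fixed $A_i$ with
$\|A_i\|_\op\le\beta$, the quantity $\langle A_iK_ju,v\rangle$ is an odd
$\beta$-Lipschitz function of $A_j$, and so has mean zero. Hence, given
any family of other blocks, the probability that $j$ collides with one of
them is at most $2N\,81^ke^{-\Lambda k'}\le e^{-20}$, by (\ref{param}).

Suppose that every $j\notin S$ is defective, or collides with some $i<j$,
or collides with some $i>j$. Then one of these three alternatives holds
for at least $N/4$ indices. For a prescribed alternative and a prescribed
set of at least $N/4$ indices, this has probability at most $e^{-5N}$. To
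see this, expose the blocks outside $S$ one at a time, in increasing order
for the first two alternatives and in decreasing order for the third.
Summing over the alternatives, the sets of indices and the choices of $S$,
we get a total of at most $3\cdot4^Ne^{-5N}\le e^{-3N}$.

Outside this event, every admissible $S$ has an index $j\notin S$ which is
not defective and collides with no index. On $\Omega_0$, take $S=S_0$ and
$K=K_j$. The first two inequalities of (\ref{goal}) hold because $j$ is
not defective. The third holds for $i\in S_0$ because
$K\in\mathcal C_{S_0}$, and for $i\notin S_0$ because
$\|A_i\|_\op\le\beta$ and there is no collision.

\medskip\noindent{\em Step II. Nearby subspaces.}
Suppose that $\Omega_0$ and (\ref{goal}) hold for $U$, and let $U'$ be an
isometry with $\|U'-U\|_\op\le n^{-2}$. For every $i$,
$$
\|G_i(U'-U)K\|_\op\le\sqrt{90n}\cdot n^{-2}\cdot2\sqrt m\le1\le\frac m{4D}.
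$$
So $M=G_jU'K$ satisfies $\|M-mI\|_\op\le m/2$, whence
$\|M^{-1}\|_\op\le2/m$. Also $\|G_iU'K\|_\op\le m/(2D)$ for $i\ne j$. The
map $J=U'KM^{-1}$ therefore has the required properties for $E=U'(\R^m)$.

\medskip\noindent{\em Step III. All subspaces.}
By comparing volumes, the set of isometries $\R^m\to\R^n$ has an
$n^{-2}$-net in the operator norm of cardinality at most
$(3n^2)^{nm}\le e^N$. With probability at least $1/2-e^{-2N}>0$, the event
$\Omega_0$ occurs and (\ref{goal}) holds for each member of the net.
Step II completes the proof. \qed

\section{Subspaces of small codimension}\label{codim}

No randomness is needed here. The copies of $V$ will be graphs of
contractions in an $\ell_\infty$-sum. Such graphs are used for a different
purpose in \cite{Ko}.

\begin{prop}\label{graph}
Let $V$ be a finite-dimensional normed space and let $d\ge1$. Every
subspace of $Z=\ell_\infty^{2d}(V)$ of codimension at most $d$ contains an
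isometric copy of $V$ which is $1$-complemented in $Z$.
\end{prop}

Case (ii) of Theorem \ref{sat} follows. Take $d=n-m$ and
$X=Z\oplus_\infty\ell_\infty^{n-2dk}$, and intersect the given subspace of
$X$ with $Z$.

\medskip\noindent{\em Proof of Proposition \ref{graph}.}
Write the subspace as the kernel of a map
$(v_i)\mapsto\sum_i\Theta_iv_i$, where $\Theta_i:V\to\R^d$. It suffices to
find an index $j$ and contractions $T_i:V\to V$, $i\ne j$, with
\begin{equation}\label{solve}
\Theta_j=\sum_{i\ne j}\Theta_iT_i.
\end{equation}
Indeed, let $Jv$ have $j$th coordinate $v$ and $i$th coordinate $-T_iv$
for $i\ne j$. Then $J$ is an isometry into the subspace, and $J$ composed
with the $j$th coordinate map is a norm one projection.

For $B:V\to V$ let $\nu(B)=\max\{\tr(BT):\|T\|\le1\}$ be its nuclear norm.
We have $\|B\|\le\nu(B)$ and $\tr B\le\nu(B)$, and $\nu(RB)\le\nu(B)$ for
every contraction $R$. Suppose that (\ref{solve}) has no solution for any
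$j$. By the separation theorem there are maps $S_j:\R^d\to V$ with
$$
\nu(S_j\Theta_j)\ge\tr(S_j\Theta_j)>\sum_{i\ne j}\nu(S_j\Theta_i).
$$
Normalize so that $\nu(S_j\Theta_j)=1$, and choose contractions $R_j$ with
$\tr(R_jS_j\Theta_j)=1$. Let $M$ be the operator on $Z$ with blocks
$M_{ji}=R_jS_j\Theta_i$. Then $\sum_i\|M_{ji}\|<2$ for each $j$, so
$\|M\|<2$. Since $M$ factors through $\R^d$, it has at most $d$ nonzero
eigenvalues, and hence $|\tr M|<2d$. But $\tr M=\sum_j\tr M_{jj}=2d$, a
contradiction. \qed

\section{Large subspaces with almost unconditional bases}\label{unc}

We start from the proportional Dvoretzky--Rogers factorization of Bourgain
and Szarek \cite{BS}. It states that, for $\eta\in(0,1)$, every
$n$-dimensional normed space has a subspace isometric to some
$(\R^q,\|\cdot\|)$ with $q\ge(1-\eta)n$ and
\begin{equation}\label{bs}
\|x\|_\infty\le\|x\|\le b|x|\qquad(x\in\R^q),
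\end{equation}
where $b$ depends only on $\eta$. Unless stated otherwise we take
$\eta=1/2$. Let $T\subset\R^q$ be the dual unit ball, so that
$|\psi|\le b$ for $\psi\in T$.

We shall show that a random set $A$ of $m$ coordinates works. The idea is
that a vector supported on $B\subset A$ can be almost normed by a
functional from a short list which depends only on $B$. Such a functional
knows little about the rest of $A$, and so it has fewer than $|B|$
significant coordinates there. This sets up an induction on $|B|$.

\medskip\noindent{\em Proof of Theorem \ref{uncond}.}
For $n<8$ the theorem is immediate from (\ref{bs}), so assume that
$\ell:=\log n\ge2$. Put $\ep=1/(4\ell^2)$ and $R=K\ell m/\sqrt n$, where
$K$ is a large universal constant.

For each nonempty $B\subset\{1,\dots,q\}$, take an $\ep$-net of the dual
ball of $(\R^B,\|\cdot\|)$ in the dual norm, and extend its elements to
members of $T$. This gives a set $\mathcal N_B\subset T$ such that
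\begin{equation}\label{net}
|\mathcal N_B|\le(12\ell^2)^{|B|},\qquad
\max_{\psi\in\mathcal N_B}\langle\psi,x\rangle\ge(1-\ep)\|x\|
\quad(x\in\R^B).
\end{equation}
These sets are fixed once and for all.

\begin{lemma}\label{few}
There is a set $A\subset\{1,\dots,q\}$ with $|A|=m$ and the following
property. For every nonempty $B\subset A$ and every
$\psi\in\mathcal N_B$ there is $Y\subset A\setminus B$ such that
$$
|Y|\le(1-1/\ell)|B|\qquad\mbox{and}\qquad
\sum_{i\in A\setminus(B\cup Y)}|\psi_i|\le2R\ell .
$$
\end{lemma}

\noindent{\em Proof.}
Choose $A$ uniformly among the sets of size $m$. With $p=m/q\le2m/n$, we
have $\pp(S\subset A)\le p^{|S|}$ for every set $S$.

Let $1\le s\le m$ and $(1-1/\ell)s<r\le m$. Consider the triples
$(B,\psi,F)$ in which $|B|=s$, $\psi\in\mathcal N_B$, and $F$ is a set of
$r$ indices outside $B$ with $|\psi_i|\ge R/r$ for all $i\in F$. A given
$\psi$ has at most $b^2r^2/R^2$ coordinates of that size. So the expected
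number of triples with $B\cup F\subset A$ is at most
\begin{align*}
&\Bigl(\frac{eqp}s\Bigr)^s(12\ell^2)^s\Bigl(\frac{eb^2rp}{R^2}\Bigr)^r\\
&\qquad\le(12e)^s\Bigl(\frac{2eb^2}{K^2}\Bigr)^r\,\ell^{2(s-r)}
\Bigl(\frac ms\Bigr)^s\Bigl(\frac rm\Bigr)^r .
\end{align*}
Since $s-r<s/\ell$, we have $\ell^{2(s-r)}\le e^s$. If $r\le s$, the
product of the last two factors is at most
$(m/s)^{s-r}\le n^{s/\ell}=e^s$. If $r>s$, it is at most
$(r/s)^s\le e^r$. As $s<2r$, the whole expression is at most $(C/K^2)^r$.
Its sum over all $s$ and $r$ is at most $\sum_{r\ge1}2r(C/K^2)^r$, which
is less than $1$ for large $K$. Fix a set $A$ for which no such triple
exists.

Given $B$ and $\psi$, arrange the numbers $|\psi_i|$, $i\in A\setminus B$,
in decreasing order. Let $Y$ consist of the first
$\lfloor(1-1/\ell)|B|\rfloor$ indices, or of all of them if there are
fewer. For $r>(1-1/\ell)|B|$ the $r$th number is less than $R/r$. The
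remaining sum is thus at most $R(1+\log m)\le2R\ell$. \qed

Now let $x\in\R^A$ and put $\Delta=\|x\|+2R\ell\|x\|_\infty$. For nonempty
$B\subset A$, choose $\psi\in\mathcal N_B$ for the vector $x1_B$ as in
(\ref{net}), and let $Y$ be given by the lemma. Then
\begin{align*}
(1-\ep)\|x1_B\|&\le\langle\psi,x\rangle-\langle\psi,x1_Y\rangle
-\langle\psi,x1_{A\setminus(B\cup Y)}\rangle\\
&\le\Delta+\|x1_Y\|.
\end{align*}
Repeat this with $Y$ in place of $B$, and so on. Put
$\tau=\lceil\ell^2\rceil\le2\ell^2$. Since $(1-1/\ell)^\tau m\le m/n<1$,
we reach the empty set in at most $\tau$ steps. Therefore
$$
\|x1_B\|\le\tau(1-\ep)^{-\tau}\Delta\le4\ell^2\Delta
\qquad\mbox{for all }B\subset A.
$$
Any change of signs of $x$ has the form $x1_B-x1_{A\setminus B}$. This
proves (\ref{uncineq}) for the unit vectors indexed by $A$, and the other
assertion is part of (\ref{bs}). \qed

\section{The limits of saturation}\label{limits}

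In this section we prove Theorem \ref{conv}. We use Kashin's theorem
\cite{Ka}: if $\theta<1$ and $m\le\theta q$, then $\R^q$ has an
$m$-dimensional subspace on which
\begin{equation}\label{kashin}
|x|\le C_\theta\|x\|_1/\sqrt q.
\end{equation}

The spaces $V$ in (a) and (c) are sums of copies of a small space $H$
which is hard to embed in a lattice of moderate dimension. A much stronger
non-embedding result of this type appears in \cite{FJS}. We need instead a
space whose ball has only polynomially many facets.

\begin{lemma}\label{H}
Let $n$ be large, let $\log^2n\le h\le n$, and put
$\delta=C_0\sqrt{(\log n)/h}$ with $C_0$ a suitable universal constant.
There are Euclidean unit vectors $u_1,\dots,u_{n^4}$ spanning $\R^h$ with
the following property. For any family of at most $n^2$ vectors
$v_i\in\R^h$, some $u\in\{u_s\}$ satisfies
$|\langle v_i,u\rangle|\le\delta|v_i|$ for all $i$.
\end{lemma}

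Let $H$ be $\R^h$ with the norm $\|w\|_H=\max_s|\langle w,u_s\rangle|$.
Then $\|u_s\|_H=1$ for all $s$, and $|v|\le\|v\|_{H^*}$ for all $v$. If
$g$ is a standard Gaussian vector in $\R^h$, then
$\E\|g\|_H\le C\sqrt{\log n}$.

In (a) and (c) we may assume that $n$ is large, since for bounded $n$ we
can take $V=\ell_2^{m+1}$. Throughout, $\kappa=m/\sqrt n$.

\medskip\noindent{\em Proof of {\rm(a)}.}
Let $h=\lceil K\log^6n\rceil$ with $K$ a large constant, let
$L=\lceil\kappa^2\log^5n\rceil$, and put $V=\ell_2^L(H)$. The dimension of
$V$ is as stated, and its distance to the Euclidean space is at most
$\sqrt h$.

Given an $n$-dimensional space, let $E$ be the span of the vectors from
Theorem \ref{uncond}, identified with $\R^m$. Let $\|x\|_{\rm u}$ be the
maximum of the norms of all sign changes of $x$. This is a
$1$-unconditional norm, so it is monotone in the absolute values of the
coordinates.

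Suppose that $J:V\to E$ is a $2$-embedding. The $i$th coordinate of $J$ is
a functional $(v_{i1},\dots,v_{iL})$ of norm at most $2$ in
$\ell_2^L(H^*)$, so $\sum_l|v_{il}|^2\le4$. Rademacher sums in a Hilbert
space have subgaussian tails \cite[Chapter 4]{LT}. Hence there are signs
$\ep_l$ such that the vectors $w_i=L^{-1/2}\sum_l\ep_lv_{il}$ satisfy
$$
\max_{i\le m}|w_i|\le C\sqrt{(\log n)/L}.
$$
The map $J_0w=J\bigl((L^{-1/2}\ep_lw)_{l\le L}\bigr)$ is a $2$-embedding
of $H$ in $E$, with coordinates $\langle w_i,w\rangle$. For $z=J_0g$ we
get $\E\|z\|\le C\sqrt{\log n}$ and
$\E\|z\|_\infty\le C(\log n)/\sqrt L$. By (\ref{uncineq}) and the choice
of $L$,
$$
\E\|z\|_{\rm u}\le C\log^{5/2}n+C\kappa L^{-1/2}\log^5n\le C\log^{5/2}n.
$$
Let $u$ be given by Lemma \ref{H} for the vectors $w_i$. Then
$|(J_0u)_i|\le\delta|w_i|=\delta\sqrt{\pi/2}\ \E|z_i|$ for all $i$. By
monotonicity and Jensen's inequality,
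$$
1\le\|J_0u\|_{\rm u}\le\delta\sqrt{\pi/2}\ \E\|z\|_{\rm u}
\le C\,\frac{\log^3n}{\sqrt h}\le\frac C{\sqrt K}.
$$
This is false for large $K$. \qed

\noindent{\em Proof of {\rm(b)}.}
Apply (\ref{bs}), with $\eta=(1-\theta)/2$, to a subspace of dimension
$\lceil m/\theta\rceil$. Then $m\le\frac{2\theta}{1+\theta}q$ and
$q\le m/\theta+1$. Let $E\subset\R^q$ be an $m$-dimensional subspace
satisfying (\ref{kashin}). If $J:\ell_\infty^k\to E$ is a $2$-embedding,
then $\sum_j|(Je_j)_i|\le2$ for each $i$. So $\|Je_j\|_1\le2q/k$ for some
$j$, and
$$
1\le\|Je_j\|\le b|Je_j|\le C_\theta\sqrt m/k.
$$
This is impossible once $k$ is a large enough multiple of $\sqrt m$. \qed

\noindent{\em Proof of {\rm(c)}.}
Let $h=\lceil K\log^2n\rceil$, with $K$ large in terms of $a$. Let
$L=\lceil\kappa/\sqrt{\log n}\rceil$ and $V=\ell_\infty^L(H)$. Let $X$ be
an $n$-dimensional subspace of $\ell_\infty^N(V)$, and pass to the
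subspace $\R^q$ of (\ref{bs}). Its norm is the maximum of
$|\langle\psi,x\rangle|$ over at most $NLn^4\le n^{a+5}$ functionals
$\psi$, each with $|\psi|\le b$.

Choose a set $A$ of $2m$ coordinates uniformly at random, and put $p=2m/q$
and $t=(a+6)\log n$. For one of the functionals $\psi$, let
$t_i=\min\{1,\ t\psi_i^2/(pb^2)\}$. Expanding a product and using
$\pp(S\subset A)\le p^{|S|}$, we obtain
$$
\E\exp\Bigl(\sum_{i\in A}t_i\Bigr)\le\prod_i\bigl(1+p(e^{t_i}-1)\bigr)
\le\exp\Bigl(2p\sum_it_i\Bigr)\le e^{2t}.
$$
By Markov's inequality and a union bound, there is a set $A$ such that
$\sum_{i\in A}t_i\le3t$ for all our functionals. For each of them, at most
$3t$ indices $i\in A$ have $t_i=1$, and the sum of $\psi_i^2$ over the
other indices of $A$ is at most $3pb^2$. Consequently,
\begin{equation}\label{poly}
\|x\|\le b\sqrt{3t}\,\|x\|_\infty+b\sqrt{3p}\,|x|\qquad(x\in\R^A).
\end{equation}

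Let $E\subset\R^A$ be an $m$-dimensional subspace satisfying
(\ref{kashin}), with $2m$ in place of $q$. Suppose that $J:V\to E$ is a
$2$-embedding. Its $i$th coordinate is a functional
$(v_{i1},\dots,v_{iL})$ with
$\sum_l|v_{il}|\le\sum_l\|v_{il}\|_{H^*}\le2$. Let $u$ be given by Lemma
\ref{H} for the $2mL\le n^2$ vectors $v_{il}$. Let $y_l$ be the image
under $J$ of the vector $u$ placed in the $l$th summand. Then
$\sum_l|(y_l)_i|\le2\delta$ for every $i\in A$. So some $l$ satisfies both
$\|y_l\|_\infty\le2\delta$ and $\|y_l\|_1\le4m\delta/L$. By
(\ref{kashin}) and (\ref{poly}),
$$
1\le\|y_l\|\le C\delta\bigl(\sqrt t+\kappa/L\bigr)
\le C_a\,\frac{\log n}{\sqrt h}\le\frac{C_a}{\sqrt K}.
$$
This is false for large $K$. \qed

\section{Appendix}

\noindent{\em Proof of Lemma \ref{H}.}
Let $g_1,\dots,g_{n^4}$ be independent standard Gaussian vectors in
$\R^h$. They span $\R^h$ almost surely. Since $h\ge\log^2n$ and $n$ is
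large, with probability at least $3/4$ all of them have length at least
$\sqrt h/2$. With probability at least $1-2n^{4h}n^{-5h}$, every matrix
formed by $h$ of them has norm at most $2\sqrt h+\sqrt{10h\log n}$.

Fix an outcome with these properties and put $u_s=g_s/|g_s|$. For a
suitable $C_0$, every set $S$ of $h$ indices satisfies
$$
\sum_{s\in S}\langle v,u_s\rangle^2\le C_0^2\log n\,|v|^2=h\delta^2|v|^2
\qquad(v\in\R^h).
$$
Thus, for each $v$, fewer than $h$ indices $s$ have
$|\langle v,u_s\rangle|>\delta|v|$. A family of at most $n^2$ vectors
excludes fewer than $n^2h<n^4$ indices, and any remaining $u_s$ will do.
\qed

\begin{thebibliography}{FKP}\footnotesize

\bibitem[AlM]{AlM} N. Alon and V. D. Milman, Embedding of $\ell_\infty^k$
in finite dimensional Banach spaces, {\em Israel J. Math.} 45 (1983),
265--280.

\bibitem[AmM]{AmM} D. Amir and V. D. Milman, Unconditional and symmetric
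sets in $n$-dimensional normed spaces, {\em Israel J. Math.} 37 (1980),
3--20.

\bibitem[BS]{BS} J. Bourgain and S. J. Szarek, The Banach--Mazur distance
to the cube and the Dvoretzky--Rogers factorization, {\em Israel J. Math.}
62 (1988), 169--180.

\bibitem[DS]{DS} K. R. Davidson and S. J. Szarek, Local operator theory,
random matrices and Banach spaces, in {\em Handbook of the Geometry of
Banach Spaces}, Vol. I, North-Holland, 2001, 317--366.

\bibitem[FJ]{FJ} T. Figiel and W. B. Johnson, Large subspaces of
$\ell_\infty^n$ and estimates of the Gordon--Lewis constant, {\em Israel
J. Math.} 37 (1980), 92--112.

\bibitem[FJS]{FJS} T. Figiel, W. B. Johnson and G. Schechtman,
Factorizations of natural embeddings of $\ell_p^n$ into $L_r$, II, {\em
Pacific J. Math.} 150 (1991), 261--277.

\bibitem[FKP]{FKP} T. Figiel, S. Kwapie\'n and A. Pe{\l}czy\'nski, Sharp
estimates for the constants of local unconditional structure of Minkowski
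spaces, {\em Bull. Acad. Polon. Sci.} 25 (1977), 1221--1226.

\bibitem[G1]{G1} E. D. Gluskin, The diameter of the Minkowski compactum is
roughly equal to $n$, {\em Funktsional. Anal. i Prilozhen.} 15 (1981),
72--73.

\bibitem[G2]{G2} E. D. Gluskin, Extremal properties of orthogonal
parallelepipeds and their applications to the geometry of Banach spaces,
{\em Mat. Sb.} 136 (1988), 85--96.

\bibitem[Go]{Go} W. T. Gowers, Symmetric block bases of sequences with
large average growth, {\em Israel J. Math.} 69 (1990), 129--151.

\bibitem[Ka]{Ka} B. S. Kashin, Sections of some finite-dimensional sets
and classes of smooth functions, {\em Izv. Akad. Nauk SSSR Ser. Mat.} 41
(1977), 334--351.

\bibitem[Ko]{Ko} T. Kobos, Finite-dimensional normed spaces without
small-norm hyperplane projections, arXiv:2610.09113.

\bibitem[LT]{LT} M. Ledoux and M. Talagrand, {\em Probability in Banach
Spaces}, Springer, 1991.

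\bibitem[LW]{LW} N. Littlestone and M. Warmuth, Relating data compression
and learnability, manuscript, 1986.

\bibitem[M]{M} V. D. Milman, The concentration phenomenon and linear
structure of finite-dimensional normed spaces, in {\em Proceedings of the
International Congress of Mathematicians (Berkeley, 1986)}, 961--975.

\bibitem[R]{R} T. Rothvoss, Constructive discrepancy minimization for
convex sets, {\em SIAM J. Comput.} 46 (2017), 224--234.

\bibitem[Si]{Si} Z. \v Sid\'ak, Rectangular confidence regions for the
means of multivariate normal distributions, {\em J. Amer. Statist. Assoc.}
62 (1967), 626--633.

\bibitem[ST1]{ST1} S. J. Szarek and N. Tomczak-Jaegermann, Saturating
constructions for normed spaces, {\em Geom. Funct. Anal.} 14 (2004),
1352--1375.

\bibitem[ST2]{ST2} S. J. Szarek and N. Tomczak-Jaegermann, Saturating
constructions for normed spaces II, {\em J. Funct. Anal.} 221 (2005),
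407--438.

\bibitem[T]{T} M. Talagrand, Embedding of $\ell_k^\infty$ and a theorem of
Alon and Milman, in {\em Geometric Aspects of Functional Analysis
(1992--1994)}, Birkh\"auser, 1995, 289--293.

\end{thebibliography}
\end{document}
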